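\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Minimax}{\textup{\textsc{Minimax}}}
\DeclareMathOperator{\val}{Val}
\DeclareMathOperator{\rc}{rc}
\DeclareMathOperator{\rew}{rew}

\title{Upper bounds for history-based pivot rules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A history-based pivot rule orders the variables as a function of the bases visited so far, and the first improving variable enters the basis. Such a rule never reads a number of the input. The rules of Bland, Cunningham, and Zadeh are of this kind and are all exponential, and recent work has begun to extend such lower bounds to whole classes of rules with limited information. We show that this cannot be done for the class of history-based rules.
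Our first result is a deterministic history-based rule with which policy iteration for Markov decision processes, and strategy improvement for parity games and stochastic games, need a strongly polynomial number of iterations.
Our second result is a deterministic history-based rule with which the simplex method solves every linear program with $n$ variables and dimension $d$ in $O(n^{\log_2 d+6})$ pivots. This matches the Kalai--Kleitman diameter bound up to a polynomial factor.
Both bounds count pivots, and not the time spent choosing them. A variant of the first rule runs in polynomial time if $\mathsf{P}=\mathsf{NP}$, so a superpolynomial lower bound for policy iteration with all efficient history-based rules would separate $\mathsf{P}$ from $\mathsf{NP}$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A pivot rule for the simplex method can be slow because no short path to the optimum exists, or because the rule does not find one. The known exponential lower bounds are all of the second kind. Every linear program has a monotone path of quasi-polynomial length~\cite{KK92,Kalai97}, and in Markov decision processes and parity games a linear number of improving switches suffices (see, e.g.,~\cite{Friedmann11}). A rule that reads the entire input can simply search for such a path. The real question is how much a rule has to know about the input in order to follow one.

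Disser, Loho, Maat, and Mosis~\cite{DLMM} recently made this question precise. They describe a pivot rule by the information it receives and the memory it keeps, and allow arbitrary decisions based on these. They prove superpolynomial lower bounds for classes of rules that see only certain rankings of the improving variables, and they propose a systematic study of further classes.

A natural next class consists of the \emph{history-based} rules. Before each pivot, such a rule chooses an order of the variables that depends only on the bases visited so far, and the first improving variable in this order enters. The rule sees no coefficients, objective values, or reduced costs. It does not even see the full set of improving variables. The class contains the rules of Bland, Cunningham, and Zadeh, which are all exponential~\cite{AC78,AF17,DFH23}, and one might expect the same of all its members. We prove that, on the contrary, this little information is enough to follow short paths.

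\medskip\noindent\textbf{Our results.}
Our first result concerns Markov decision processes and games.

\begin{theorem}[Informal version]\label{thm:gamesInformal}
There is a deterministic history-based rule with which policy iteration solves every Markov decision process with $N$ actions in $O(N^5)$ iterations, whatever the rewards and transition probabilities. The same bound holds for strategy improvement on stochastic games. For parity games with $N$ edges, $O(N^3\log N)$ iterations suffice.
\end{theorem}

The theorem extends to principal pivoting for linear complementarity problems with a P-matrix. Our second result concerns arbitrary linear programs.

\begin{theorem}[Informal version]\label{thm:lpInformal}
There is a deterministic history-based rule with which the simplex method solves every linear program with $n$ variables and dimension $d$ in $O(n^{\log_2 d+6})$ pivots. For every fixed constraint matrix, some deterministic history-based rule is within a factor $O(n^4)$ of the best worst-case pivot count of any rule.
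\end{theorem}

To our knowledge, no deterministic rule that uses only the signs of the reduced costs was known to be subexponential in any of these settings. The best known bounds for randomized rules of this kind have the form $2^{n^{\Theta(1)}}$.

Both theorems use the same rule. It keeps track of all combinatorial types of instances that are consistent with the history, and it pivots so as to exclude as many as possible. There are only $2^{O(n^3)}$ types, so it suffices to exclude an inverse polynomial fraction in every round. The difficulty is that the simplex method can neither jump to an informative basis nor undo a pivot. The remaining instances might agree almost unanimously along every short path, while each has its own shortcut to the optimum. The main part of the proofs shows that this is impossible.

Our rules need polynomially many bits of memory, but we do not know how to evaluate them in polynomial time. We therefore obtain no faster algorithm for any of these problems. What we obtain is a limit on lower bounds that rest on a lack of information. Our third result shows that restricting attention to efficient rules does not easily avoid this limit.

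\begin{theorem}[Informal version]\label{thm:barrierInformal}
If every history-based rule that is computable in polynomial time needs superpolynomially many iterations on Markov decision processes, or on parity games, then $\mathsf{P}\neq\mathsf{NP}$.
\end{theorem}

\medskip\noindent\textbf{Related work.}
Lower bounds for classes of pivot rules were given in~\cite{Black26,DLMM}. They are consistent with our results. In particular, the rules of~\cite{DLMM} see the ranks of the improving variables but not their names, and the lower bounds there allow at most logarithmically many bits of memory. The randomized rules \textsc{RandomEdge} and \textsc{RandomFacet} are superpolynomial on Markov decision processes~\cite{FHZ11}.

The best previous upper bounds for combinatorial rules are the subexponential bounds for \textsc{RandomFacet} and its variants~\cite{Kalai92,MSW96,HZ15}; see~\cite{HZ26} for the current state on acyclic cubes. Weber and Widmer~\cite{WW22} showed that realizability makes sink-finding easier within a special family of cube orientations. Recently, OpenAI announced a strongly polynomial algorithm for linear programming and mean payoff games~\cite{OpenAI26,Comin26}, which works with the numerical data, as well as a disproof of the polynomial Hirsch conjecture (as reported in~\cite{CW26}). We use neither result. Granting the latter, the first bound in Theorem~\ref{thm:lpInformal} cannot be made polynomial by any pivot rule.

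We borrow several ideas. Shrinking a set of consistent hypotheses is the halving method of learning theory~\cite{Littlestone88}, and our rule selects its experiments like Knuth's strategy for Mastermind~\cite{Knuth76}. Lemma~\ref{lem:split} adapts the certificate criteria for query learning~\cite{Hegedus95,HPRW96} to walks that cannot be reversed, and Section~\ref{sec:barrier} uses approximate counting as in~\cite{BCGKT96}. Sign patterns were used to count polytopes in~\cite{GP86} and realizable cube orientations in~\cite{FGKS14}, and Grigoriev~\cite{Grigoriev00} combined them with halving. The recursion in Section~\ref{sec:lp} is that of Kalai and Kleitman~\cite{KK92}. Similar in spirit is the result of Chen, Li, and Yannakakis~\cite{CLY24} that fixed points of $\ell_\infty$-contractions can be approximated with polynomially many queries when computation is free. Their queries are numerical and may be placed anywhere.

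\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and we write $B+i$ and $B-j$ for adding an element to a set and removing one from it.

\medskip\noindent\textbf{The simplex method} is applied to a linear program
\begin{equation}\label{eq:LP}\tag{LP}
\max\{c^\top x : Ax=b,\ x\ge 0\},
\end{equation}
where $A\in\R^{m\times n}$ has rank $m$ and $1\le m<n$. We call $d=n-m$ its \emph{dimension}. As in~\cite{DLMM}, we assume that the optimum is finite and that a feasible basis is given. The \emph{reduced cost} of an index $i$ at a basis $B$ is $\rc_B(i)=c_i-c_B^\top A_B^{-1}A_i$, and $i$ is \emph{improving} if $\rc_B(i)>0$.

The program is \emph{non-degenerate} if $A_B^{-1}b>0$ for every feasible basis $B$. In this case, for every improving index $i$ there is exactly one $j\in B$ such that $B+i-j$ is a feasible basis, and this pivot strictly increases the objective value.

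On degenerate programs we select the leaving index by the lexicographic ratio test. This amounts to replacing $b$ by $b+A_{B_0}(\delta,\delta^2,\dots,\delta^m)^\top$, where $B_0$ is the initial basis and $\delta>0$ is sufficiently small. The new program is non-degenerate, has the same reduced costs and a finite optimum, and its feasible bases are feasible for the original program. Hence it suffices to treat non-degenerate programs.

\medskip\noindent\textbf{Markov decision processes and games} have a sink $\top$ and finitely many other states, each owned by player~0 or player~1. Every state $s\neq\top$ has its own non-empty set of actions. An action $a$ yields the reward $\rew(a)$ and moves to the state $s'$ with probability $P_{a,s'}$. Player~0 maximizes the expected total reward and player~1 minimizes it. A \emph{strategy}, or \emph{policy}, selects one action in each state of a player. We consider three models; see~\cite{DLMM,Games23,Puterman94} for background.
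\begin{itemize}
\item In a \emph{weak unichain Markov decision process}, player~1 owns no state. A strategy is \emph{admissible} if it reaches $\top$ with probability one from every state, and some optimal strategy is required to be admissible.
\item In a \emph{stopping stochastic game}, every pair of strategies reaches $\top$ with probability one from every state, and all strategies are admissible. This includes discounted games and processes with any discount factor.
\item In a \emph{sink parity game}, the actions are the edges of a directed graph. Each of the $t\ge2$ states $s\ne\top$ has an integer priority $p(s)$, and its actions have reward $(-t)^{p(s)}$. A strategy of player~0 (player~1) is admissible if the highest priority is even (odd) on every cycle outside the sink that it permits. Both players are required to have an admissible strategy.
\end{itemize}
Against an admissible strategy $\sigma$ of player~0, player~1 has a counterstrategy $\bar\sigma$ that is optimal from all states. The resulting total reward from $s$ is finite and is denoted by $\val_\sigma(s)$, with $\val_\sigma(\top)=0$. The reduced cost of an action $a$ in the state $s$ is
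\begin{equation}\label{eq:rc}
\rc_\sigma(a)=\rew(a)+\sum_{s'}P_{a,s'}\val_\sigma(s')-\val_\sigma(s).
\end{equation}
It vanishes for the actions of $\sigma$ and $\bar\sigma$. An action of player~0 is \emph{improving} if its reduced cost is positive.

\medskip\noindent\textbf{Policy iteration} and \textbf{strategy improvement} start from an admissible strategy of player~0 and switch to one improving action at a time. We use two standard facts, which hold in all three models. An improving switch yields an admissible strategy, increases some value, and decreases none. An admissible strategy without improving actions is optimal.

\medskip\noindent\textbf{Linear complementarity problems} ask for $w,z\ge0$ with $w=Mz+q$ and $w^\top z=0$. We assume that $M\in\R^{m\times m}$ is a \emph{P-matrix}, that is, its principal minors are positive. Then the solution exists and is unique, and principal submatrices and principal pivot transforms of $M$ are again P-matrices~\cite{CPS92}. Every choice of one variable from each pair $\{w_i,z_i\}$ is a basis. \emph{Principal pivoting} repeatedly replaces a negative basic variable by its partner, and we call such a partner \emph{improving}.

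\medskip\noindent\textbf{Sign patterns} of polynomials are few. Any $s\ge p\ge2$ real polynomials of degree at most $D$ in $p$ variables attain at most $(50Ds/p)^p$ sign vectors in $\{-,0,+\}^s$; see~\cite[Thm.~6.2.1]{Matousek02}, which goes back to Warren~\cite{Warren68}. A matrix with at most $n+1$ rows and at most $n+1$ columns has at most $4^{n+1}$ minors, each of degree at most $n+1$ in the entries. This gives the following.

\begin{lemma}\label{lem:minors}
The minors of real matrices with at most $n+1$ rows and at most $n+1$ columns attain $2^{O(n^3)}$ sign patterns.
\end{lemma}

\section{History-based pivot rules}\label{sec:rules}

We first isolate the part of an instance that affects a history-based rule. Throughout, we fix $1\le m<n$ and write $d=n-m$.

\begin{definition}\label{def:system}
A \emph{pivot system} $h$ consists of
\begin{itemize}
\item a family of $m$-element subsets of $[n]$, called \emph{feasible bases},
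\item a set $\Gamma_h(B)\subseteq[n]\setminus B$ of \emph{improving indices} for every feasible basis $B$,
\item a \emph{leaving index} $j\in B$ for every feasible basis $B$ and every $i\in\Gamma_h(B)$, such that $B+i-j$ is a feasible basis.
\end{itemize}
For $F\subseteq[n]$, a feasible basis $B$ is \emph{$F$-optimal} if $B\subseteq F$ and $\Gamma_h(B)\cap F=\emptyset$. It is \emph{optimal} if it is $[n]$-optimal.
\end{definition}

All problems of Section~\ref{sec:prelim} define pivot systems. In a process or game, the indices are the actions of player~0, and the feasible bases are that player's admissible strategies. In a complementarity problem, every choice of one variable per pair counts as a feasible basis.

By an \emph{order} we mean a linear order of $[n]$. To \emph{apply} an order $\pi$ at a non-optimal feasible basis $B$ means to let the first element of $\Gamma_h(B)$ with respect to $\pi$ enter.

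\begin{definition}\label{def:history}
A \emph{history-based pivot rule} is a function that assigns an order to every sequence $(B_0,\dots,B_t)$ of $m$-element subsets of $[n]$. When the bases $B_0,\dots,B_t$ have been visited and $B_t$ is not optimal, $B_{t+1}$ is obtained by applying this order at $B_t$. A \emph{randomized} history-based rule is a probability distribution over such functions.
\end{definition}

\begin{example}
Bland's rule always uses the same order. Cunningham's rule shifts a fixed cyclic order so that it starts after the last entering index. Zadeh's rule sorts the indices by how often they have entered. \textsc{RandomEdge} draws a new uniformly random order in every step.
\end{example}

A \emph{word} is a finite sequence $u=\pi_1\cdots\pi_t$ of orders. We write $|u|=t$ and denote the empty word by $\varepsilon$. The \emph{run} of $u$ from $B_0$ in $h$ is the sequence $(B_0,\dots,B_t)$ obtained by applying $\pi_1,\dots,\pi_t$ in turn. It is undefined if $B_0$ is not feasible in $h$, or if an optimal basis is reached after fewer than $t$ pivots.

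Our rule is given in Algorithm~\ref{alg:minimax}. Its parameters are a finite family $\cH$ of pivot systems, possibly with repetitions, and a round length $L\ge1$. Ties are broken in some fixed way. The choices depend only on the parameters and the visited bases, so the rule is deterministic and history-based.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$\Minimax(\cH,L)$}\label{alg:minimax}
$V\gets\cH$\;
\While{the current basis $B$ is not optimal}{
  for all $u$ and $\rho$, let $g(u,\rho)$ be the number of $h\in V$ in which the run of $u$ from $B$ is defined and equals $\rho$\;
  choose a word $u$ of length $L$ that minimizes $\max_\rho g(u,\rho)$\;
  apply the orders of $u$ in turn, and stop if an optimal basis is reached\;
  $V\gets\{h\in V:\text{the run of $u$ from $B$ in $h$ is the observed one}\}$\;
}
\end{algorithm}

The rule makes little progress only if the members of $V$ almost agree on the run of every word. Their majority opinion then describes a world in which the optimum is far away. This world need not belong to $\cH$, but any few of its paths occur together in a member of $\cH$. The next definition captures this situation.

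\begin{definition}\label{def:forecast}
Let a set $B_u\subseteq[n]$ be given for every word $u$ with $|u|\le L$. A pivot system \emph{realizes} the word $u=\pi_1\cdots\pi_t$ if its run of $u$ from $B_\varepsilon$ is defined and equals $(B_\varepsilon,B_{\pi_1},B_{\pi_1\pi_2},\dots,B_u)$. The family $(B_u)_{|u|\le L}$ is a \emph{$(k,L)$-forecast} for $\cH$ if, for any at most $k$ words of length at most $L$, some member of $\cH$ realizes all of them.
\end{definition}

\begin{lemma}\label{lem:split}
Let $k\ge2$ and suppose that $\cH$ has no $(k,L)$-forecast. Then, for every non-empty $V\subseteq\cH$ and every $B$, there is a word $u$ of length $L$ with $g(u,\rho)\le(1-1/k)|V|$ for all $\rho$.
\end{lemma}

\begin{proof}
Otherwise, every word $u$ of length $L$ has a run $\rho_u$ from $B$ that is shared by a subfamily $V_u\subseteq V$ with $|V\setminus V_u|<|V|/k$. Any $k$ of these subfamilies have a common member. In particular any two of them do, so $\rho_u$ and $\rho_{u'}$ agree along the common prefix of $u$ and $u'$. For a word $v$ with $|v|\le L$, we may therefore define $B_v$ as the basis reached after $|v|$ pivots of $\rho_u$, where $u$ is any word of length $L$ with prefix $v$. All members of $V_u$ realize $v$. Hence $(B_v)_{|v|\le L}$ is a $(k,L)$-forecast, a contradiction.
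\end{proof}

\begin{lemma}\label{lem:minimax}
Let $k\ge2$ and suppose that $\cH$ has no $(k,L)$-forecast. Then $\Minimax(\cH,L)$ needs at most $L(k\ln|\cH|+1)$ pivots on every $h\in\cH$, from every feasible basis.
\end{lemma}

\begin{proof}
The system $h$ is never removed from $V$. After $t$ updates of $V$, Lemma~\ref{lem:split} gives $1\le|V|\le(1-1/k)^t|\cH|$, so $t\le k\ln|\cH|$. Every round but the last ends with an update.
\end{proof}

In the terminology of~\cite{DLMM}, our rule has the information function $(B,\Gamma_h(B))$, and its memory states are the histories that can occur. If it needs at most $T$ pivots, there are at most $2^n|\cH|(T+1)$ of these. This amounts to polynomially many bits in all our applications. The families in Sections~\ref{sec:games} and~\ref{sec:lp} can be listed by quantifier elimination over the reals (for rational $A$, where a matrix $A$ is fixed), so the rules are computable.

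The same argument shows that no history-based rule is much better than $\Minimax$, even with randomization.

\begin{observation}\label{obs:optimal}
Suppose that a randomized history-based rule needs at most $T>0$ pivots in expectation, on every $h\in\cH$ and from every feasible basis. Then $\Minimax(\cH,L)$ with $L=\lceil 2T\rceil$ needs at most $L(\log_2|\cH|+1)$ pivots.
\end{observation}

\begin{proof}
It suffices to show that every update at least halves $|V|$. If this fails at a basis $B$, then every word $u$ of length $L$ has a run $\rho_u$ from $B$ that is shared by more than half of $V$. As before, these runs agree along common prefixes. Fix the random choices of the given rule, and answer its orders according to these runs. This produces a word $u$ of length $L$, and the rule makes at least $L$ pivots on every system that shares $\rho_u$. Averaged over the members of $V$ in which $B$ is feasible, the expected number of pivots thus exceeds $L/2\ge T$, a contradiction.
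\end{proof}

It remains to exclude forecasts, for which we fix some notation. Consider a $(k,L)$-forecast. Every word is realized by some system, so $B_{u\pi}=B_u+i-j$ for some $i\notin B_u$ and $j\in B_u$. We say that the word $u\pi$ \emph{drops} $j$. For each $F\subseteq[n]$, fix an order $\pi_F$ that lists the elements of $F$ first, and write $\pi_i=\pi_{\{i\}}$ from now on. We call a word $u$ \emph{$F$-closed} if
\[
|u|<L,\qquad B_u\subseteq F,\qquad\text{and}\qquad B_{u\pi_F}\not\subseteq F.
\]
The following facts are immediate from the definitions.

\begin{observation}\label{obs:closed}
Let $|u|<L$.
\begin{enumerate}
\item[(i)] If $B_u\subseteq F$ and $h$ realizes $u\pi_F$, then $u$ is $F$-closed if and only if $B_u$ is $F$-optimal in $h$.
\item[(ii)] If $i\notin B_u$ and $h$ realizes $u\pi_i$, then $i\in\Gamma_h(B_u)$ if and only if $i\in B_{u\pi_i}$.
\item[(iii)] The word $u$ is $B_u$-closed, and it is not $[n]$-closed.
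\end{enumerate}
\end{observation}

Note also that a system that realizes a word realizes all its prefixes. By (iii), we can refute a forecast by constructing an $[n]$-closed word. We do so by induction. The whole induction may involve exponentially many words, but each single step needs only linearly many to be realized together, and different steps may use different systems.

\section{Upper bounds for policy iteration and strategy improvement}\label{sec:games}

In this section we prove the formal version of Theorem~\ref{thm:gamesInformal}.

\begin{theorem}\label{thm:games}
For each of the following problems there is a deterministic history-based rule, depending only on the sizes $N$, $n$, and $m$, that reaches an optimal solution from every feasible basis within the stated number of iterations:
\begin{enumerate}
\item[(i)] $O(N^5)$ for weak unichain Markov decision processes and stopping stochastic games with $N$ actions and arbitrary real data,
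\item[(ii)] $O(N^3\log N)$ for sink parity games with $N$ edges,
\item[(iii)] $O(N^5)$ for linear complementarity problems with a P-matrix and $N$ variables.
\end{enumerate}
\end{theorem}

We first identify a property that these problems share. We then show that it excludes forecasts of linear length, and finally we count the systems.

\subsection{Switching systems}

The following notion is a variant of unique sink orientations~\cite{SW78,SW01} that allows for ties and for inadmissible strategies.

\begin{definition}\label{def:switching}
A pivot system $h$ is a \emph{switching system} if
\begin{enumerate}
\item[(S1)] $[n]$ can be partitioned into $m$ blocks such that every feasible basis contains exactly one index from each block,
\item[(S2)] for every $F\subseteq[n]$ that contains a feasible basis, an $F$-optimal basis exists, and all $F$-optimal bases $B$ have the same set $\Gamma_h(B)$.
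\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:areswitching}
All problems in Theorem~\ref{thm:games} define switching systems.
\end{lemma}

\begin{proof}
In a process or game, the blocks are the action sets of the states of player~0. An $F$-optimal strategy is found by applying improving switches in $F$ as long as possible. This terminates because the values increase.

Let $\sigma$ and $\tau$ be $F$-optimal. Then $\rc_\sigma(a)\le0$ for all actions $a$ of $\tau$ and of $\bar\sigma$. We claim that the pair $(\tau,\bar\sigma)$ reaches the sink with probability one. In the first two models this holds by definition. In a sink parity game, summing~\eqref{eq:rc} around a cycle of $(\tau,\bar\sigma)$ outside the sink shows that its total reward is at most zero. But $\tau$ is admissible, so the highest priority $p$ on the cycle is even, and the total reward is at least $t^p-(t-1)t^{p-1}>0$. This proves the claim.

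Summing~\eqref{eq:rc} along the play and taking expectations now shows that the total reward of $(\tau,\bar\sigma)$ from any state $s$ is at most $\val_\sigma(s)$. Hence $\val_\tau\le\val_\sigma$, and equality follows by symmetry. By~\eqref{eq:rc}, both strategies have the same improving actions.

In a complementarity problem, the blocks are the pairs $\{w_i,z_i\}$. After a principal pivot transform, we may assume that $F$ contains all $w_i$. Let $I=\{i:z_i\in F\}$. A basis in $F$ is $F$-optimal if and only if its basic solution solves the complementarity problem given by $M_{II}$ and $q_I$. This problem has a unique solution. Together with $z_i=0$ for $i\notin I$, it determines all variables, and the resulting vector is the basic solution of some basis in $F$. So $F$-optimal bases exist and have the same basic solution, and hence the same improving indices.
\end{proof}

The next lemma is the familiar reason why these problems admit short improving paths.

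\begin{lemma}\label{lem:goodswitch}
Let $h$ be a switching system, and let $B\subseteq F$ be a feasible basis that is not $F$-optimal. Then there is an index $i\in\Gamma_h(B)\cap F$, with leaving index $j$, such that every $(F-j)$-optimal basis is $F$-optimal.
\end{lemma}

\begin{proof}
Let $C$ be $F$-optimal. If $\Gamma_h(B)\cap C=\emptyset$, then $B$ and $C$ are both $(B\cup C)$-optimal. By (S2), the set $\Gamma_h(B)=\Gamma_h(C)$ would then be disjoint from $F$, contrary to our assumption. So there is an index $i\in\Gamma_h(B)\cap C$. By (S1), its leaving index $j$ lies in the block of $i$, and thus $j\notin C$. Hence $C$ is $(F-j)$-optimal. By (S2), every $(F-j)$-optimal basis has the improving set $\Gamma_h(C)$, which is disjoint from $F$.
\end{proof}

\subsection{Excluding forecasts}

We cannot simply follow Lemma~\ref{lem:goodswitch} through a forecast, since the good index depends on the system. Instead, we try all indices and solve the resulting subproblems inductively. Only afterwards do we choose a system, one that realizes all these attempts at once. One attempt succeeds in this system, and the success is visible in the forecast itself.

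\begin{lemma}\label{lem:noforecastSwitching}
A family of switching systems has no $(2d+1,d+1)$-forecast.
\end{lemma}

\begin{proof}
Suppose there is such a forecast, and let $L=d+1$. We prove the following claim by induction on $r$.
\begin{quote}
If $B_u\subseteq F$, $|F|=m+r$, and $|u|+r<L$, then some word with prefix $u$ is $F$-closed.
\end{quote}
For $u=\varepsilon$ and $F=[n]$, the claim contradicts Observation~\ref{obs:closed}(iii).

If $r=0$, then $F=B_u$ and $u$ is $F$-closed. Now let $r\ge1$, and assume that $u$ itself is not $F$-closed. Let
\[
J=\{i\in F\setminus B_u: i\in B_{u\pi_i}\}.
\]
For $i\in J$, let $j_i$ be the index dropped by $u\pi_i$, and let $F_i=F-j_i$. Then $B_{u\pi_i}\subseteq F_i$ and $|F_i|=m+r-1$. By induction, there is an $F_i$-closed word $v_i$ with prefix $u\pi_i$.

Consider the words
\[
u\pi_F,\qquad u\pi_i\quad\text{for } i\in F\setminus(B_u\cup J),\qquad v_i\pi_{F_i}\ \text{ and }\ v_i\pi_F\quad\text{for } i\in J.
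\]
These are at most $2r+1\le2d+1$ words of length at most $L$, so some switching system $h$ realizes all of them. In particular, $h$ realizes $u\pi_i$ for every $i\in F\setminus B_u$. By Observation~\ref{obs:closed}, the following hold in $h$:
\begin{itemize}
\item the basis $B_u$ is not $F$-optimal,
\item $\Gamma_h(B_u)\cap F=J$, and the leaving index of $i\in J$ is $j_i$,
\item the basis $B_{v_i}$ is $F_i$-optimal for every $i\in J$.
\end{itemize}
By Lemma~\ref{lem:goodswitch}, $B_{v_i}$ is $F$-optimal in $h$ for some $i\in J$. Since $h$ realizes $v_i\pi_F$, the word $v_i$ is $F$-closed.
\end{proof}

Together with Lemma~\ref{lem:minimax}, this gives a bound for arbitrary families.

\begin{theorem}\label{thm:switching}
For every family $\cH$ of switching systems, $\Minimax(\cH,d+1)$ needs at most $(d+1)\bigl((2d+1)\ln|\cH|+1\bigr)$ pivots on every member of $\cH$, from every feasible basis.
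\end{theorem}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:games}]
Let $\cH$ be the set of switching systems that arise from the respective problem with the given sizes. Since $d<N$, by Lemma~\ref{lem:areswitching} and Theorem~\ref{thm:switching} it suffices to show that $\ln|\cH|$ is $O(N^3)$ in cases (i) and (iii), and $O(N\log N)$ in case (ii).

(i) There are $2^{O(N\log N)}$ ways to assign actions to states and states to players. Fix one. Let $A$ be the matrix with a row for every state other than $\top$ and, for every action $a$ in a state $s$, the column $e_s-(P_{a,s'})_{s'\neq\top}$. Let $c$ be the vector of rewards.

Consider a pair of strategies with action set $D$. It reaches the sink with probability one from every state if and only if $\det A_D\neq0$. In this case its total rewards form the row vector $c_D^\top A_D^{-1}$, and the reduced cost of an action $a$ with respect to them is
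\begin{equation}\label{eq:schur}
c_a-c_D^\top A_D^{-1}A_a=\det\begin{pmatrix}A_D&A_a\\ c_D^\top&c_a\end{pmatrix}\Big/\det A_D .
\end{equation}
A counterstrategy is optimal if and only if no action of player~1 has negative reduced cost. Thus the signs of the minors of $\binom{A}{c^\top}$ determine the admissible strategies, their optimal counterstrategies, and their improving actions. Lemma~\ref{lem:minors} gives the bound.

(ii) The system is determined by the graph, the owners, the parity of the highest priority on each cycle, and the comparisons between the total rewards of simple paths. Consider two simple paths, and let $p$ be the highest priority that they collect a different number of times; if there is none, their rewards are equal. The priority $p$ contributes at least $t^p$ in absolute value to the difference of the rewards, while all lower priorities together contribute at most $(t-1)t^{p-1}$. So only the relative order and the parities of the priorities matter, and we may assume that they lie in $[2N]$. This leaves $2^{O(N\log N)}$ games.

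(iii) By Cramer's rule, the system is determined by the signs of the minors of the matrix $(I\mid -M\mid q)$, where $I$ is the identity matrix. Lemma~\ref{lem:minors} applies again.
\end{proof}

\section{Upper bounds for the simplex method}\label{sec:lp}

We now prove the formal version of Theorem~\ref{thm:lpInformal}. For a matrix $A$, let $\Delta(A)$ be the smallest number such that every non-degenerate program~\eqref{eq:LP} with matrix $A$ and finite optimum can be solved by at most $\Delta(A)$ improving pivots from every feasible basis. Every pivot rule, whatever its information, needs $\Delta(A)$ pivots on some such program.

\begin{theorem}\label{thm:lp}
Let $1\le m<n$ and $d=n-m$.
\begin{enumerate}
\item[(i)] There is a deterministic history-based rule with which the simplex method solves every program~\eqref{eq:LP} with finite optimum in $O(n^{\log_2d+6})$ pivots, from every feasible basis.
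\item[(ii)] For every matrix $A$, there is a deterministic history-based rule that does so in $O(n^4\Delta(A))$ pivots for all programs with matrix $A$.
\end{enumerate}
\end{theorem}

Here degenerate programs are handled by the lexicographic ratio test, as described in Section~\ref{sec:prelim}. Let $\cH_{m,n}$ be the set of pivot systems of non-degenerate programs~\eqref{eq:LP} with finite optimum, and let $\cH_A\subseteq\cH_{m,n}$ consist of those arising from the matrix $A$.

\subsection{Unknown constraint matrix}

Kalai and Kleitman reach half of the facets by short paths, move to the best vertex on the best of these facets, and note that none of them is met again. A forecast has no objective function, so it has no best facet. We therefore carry out their step for all these facets, and show that it cannot fail for all of them in a single linear program.

For integers $r,s\ge0$, define $\ell(0,s)=0$, $\ell(r,0)=1$ for $r\ge1$, and
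\[
\ell(r,s)=\ell(r-1,s)+2\ell(r,s-1)\qquad\text{for }r,s\ge1.
\]
By induction and Pascal's rule,
\begin{equation}\label{eq:ell}
\ell(r,s)=2^s\binom{r+s-1}{s}\le(2r)^s\qquad\text{for }r\ge1.
\end{equation}

\begin{lemma}\label{lem:noforecastLP}
The family $\cH_{m,n}$ has no $(2n,L)$-forecast for $L=\ell(d,\lfloor\log_2n\rfloor+1)+1$.
\end{lemma}

\begin{proof}
Suppose there is such a forecast. An \emph{$F$-extension} of a word $u$ is a word $v$ with prefix $u$ such that all bases along $v$, from $B_u$ to $B_v$, are contained in $F$. It has $|v|-|u|$ \emph{steps}, and it is \emph{proper} if $v\ne u$. We prove the following claim by induction on $r+s$.
\begin{quote}
Let $B_u\subseteq F$ and $|F|=m+r$, let $S\subseteq[n]$ with $|S|<2^s$, and let $|u|+\ell(r,s)<L$. Then $u$ has an $F$-extension with at most $\ell(r,s)$ steps that is $F$-closed, or that is proper and drops an index outside $S$.
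\end{quote}
For $u=\varepsilon$, $F=S=[n]$, and $s=\lfloor\log_2n\rfloor+1$, the claim yields an $[n]$-closed word, which contradicts Observation~\ref{obs:closed}(iii).

If $r=0$, then $u$ is $F$-closed. If $r\ge1$ and $s=0$, then $S=\emptyset$, and either $u$ is $F$-closed or $u\pi_F$ is a proper $F$-extension. Now let $r,s\ge1$ and suppose that the claim fails, that is,
\begin{itemize}
\item[$(*)$] no $F$-extension of $u$ with at most $\ell(r,s)$ steps is $F$-closed, and every proper one drops an index in $S$.
\end{itemize}
Let $R$ be the set of indices dropped by proper $F$-extensions of $u$ with at most $\ell(r,s-1)$ steps. Then $R\subseteq S\cap F$. If $|R|<2^{s-1}$, the claim for $(u,F,R,s-1)$ would contradict $(*)$ or the definition of $R$. Hence $|R|\ge2^{s-1}$. In particular, $R\neq\emptyset$ and $|S\setminus R|<2^{s-1}$.

For every $j\in R$, we extend $u$ in three stages. They take at most $\ell(r,s-1)$, $\ell(r-1,s)$, and $\ell(r,s-1)$ steps, respectively. So the length condition of the claim holds in each stage, and $(*)$ applies to all words that we construct.
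\begin{enumerate}
\item By the definition of $R$, some $F$-extension $u_j$ of $u$ drops $j$. Then $B_{u_j}\subseteq F-j$.
\item Apply the claim to $(u_j,F-j,S,s)$. By $(*)$, the resulting extension $v_j$ does not drop an index outside $S$. So $v_j$ is $(F-j)$-closed.
\item Apply the claim to $(v_j,F,S\setminus R,s-1)$. By $(*)$, the resulting extension $w_j$ is not $F$-closed. So it is a proper extension of $v_j$ and drops an index $\varphi(j)\notin S\setminus R$. By $(*)$ again, $\varphi(j)\in S$, and hence $\varphi(j)\in R$.
\end{enumerate}

The words $v_j\pi_{F-j}$ and $w_j$, for $j\in R$, are at most $2n$ words of length at most $L$. So one non-degenerate linear program realizes all of them. Let $z(B)$ be the objective value of a feasible basis $B$ in this program. By Observation~\ref{obs:closed}(i), the basis $B_{v_j}$ is $(F-j)$-optimal, so it maximizes $z$ among the feasible bases contained in $F-j$. The basis $B_{w_j}$ is reached from $B_{v_j}$ by at least one improving pivot, and it is contained in $F-\varphi(j)$. Therefore
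\[
z(B_{v_j})<z(B_{w_j})\le z(B_{v_{\varphi(j)}})\qquad\text{for all }j\in R.
\]
This is impossible for an index $j\in R$ that maximizes $z(B_{v_j})$.
\end{proof}

\subsection{Known constraint matrix}

If only $b$ and $c$ are unknown, then realizing a word is a convex condition. This allows us to realize an entire forecast by one program. We use Helly's theorem: finitely many convex sets in $\R^p$ have a common point if any at most $p+1$ of them do.

\begin{lemma}\label{lem:noforecastA}
The family $\cH_A$ has no $(2n,\Delta(A)+1)$-forecast.
\end{lemma}

\begin{proof}
Suppose there is such a forecast. Every $B_u$ is a basis of $A$, since $u$ is realized. Let $K_u\subseteq\R^{m+n}$ be the set of all $(b,c)$ such that
\begin{itemize}
\item $A^\top y\ge c$ for some $y\in\R^m$,
\item $A_{B_v}^{-1}b>0$ for every prefix $v$ of $u$,
\item for every prefix $v\pi$ of $u$, the index $i\in B_{v\pi}\setminus B_v$ has $\rc_{B_v}(i)>0$, and every index $i'$ that precedes $i$ in $\pi$ has $\rc_{B_v}(i')\le0$.
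\end{itemize}
The set $K_u$ is convex, and it contains the data of every non-degenerate program with matrix $A$ and finite optimum that realizes $u$. Since $m+n+1\le2n$, Helly's theorem gives a point $(b,c)$ that lies in all sets $K_u$.

The conditions on $b$ are open and do not involve $c$. So we may perturb $b$ until no vector $A_B^{-1}b$ has a zero entry. The resulting program is non-degenerate, and its optimum is finite by the first condition. Since its leaving indices are determined by feasibility, it realizes every word.

In this program, an optimal basis is reached from $B_\varepsilon$ by some entering indices $i_1,\dots,i_t$ with $t\le\Delta(A)$. Then $B_u$ is optimal for $u=\pi_{i_1}\cdots\pi_{i_t}$. But the program also realizes $u\pi$ for any order $\pi$, a contradiction.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
By Cramer's rule and~\eqref{eq:schur}, the pivot system of a non-degenerate program is determined by the signs of the minors of $\bigl(\begin{smallmatrix}A&b\\ c^\top&0\end{smallmatrix}\bigr)$. So Lemma~\ref{lem:minors} gives $\ln|\cH_{m,n}|=O(n^3)$. We apply Lemma~\ref{lem:minimax} with $k=2n$ and obtain $O(n^4L)$ pivots in both cases.

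For (i), we take $L$ from Lemma~\ref{lem:noforecastLP}. By~\eqref{eq:ell},
\[
L-1\le(2d)^{\log_2n+1}=2d\cdot n^{\log_2d+1}\le 2n^{\log_2 d+2}.
\]
For (ii), we take $L=\Delta(A)+1$ from Lemma~\ref{lem:noforecastA}; if $\Delta(A)=0$, no pivot is ever made.
\end{proof}

Part (i) reproduces one particular diameter bound, while part (ii) applies to every bound on $\Delta(A)$. We do not know whether the two can be combined.

\begin{question}
Is there a single history-based rule that solves all programs with $m$ constraints and $n$ variables in $n^{O(1)}\cdot\max_A\Delta(A)$ pivots?
\end{question}

\section{A barrier to lower bounds for efficient rules}\label{sec:barrier}

Finally, we bound the cost of choosing the pivots. We say that a Boolean circuit \emph{describes} a pivot system if, on input $(B,i)$, it reports whether $B$ is feasible, whether $i$ is improving, and which index leaves. We fix a binary encoding of circuits.

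\begin{theorem}\label{thm:barrier}
There is one deterministic history-based rule that needs $O(n^2\lambda)$ pivots on every switching system described by a circuit of $\lambda$ bits. The rule is given neither the circuit nor $\lambda$. It can be evaluated in space polynomial in $n$ and $\lambda$, and in polynomial time if $\mathsf{P}=\mathsf{NP}$.
\end{theorem}

Improving switches can be computed in polynomial time in processes and games with rational data; in parity games we first reduce the priorities to $[2N]$. So these instances are described by circuits of polynomial size, and Theorem~\ref{thm:barrier} implies Theorem~\ref{thm:barrierInformal}, with time and iterations measured in the encoding length of the input.

The proof uses Stockmeyer's theorem~\cite{Stockmeyer85}: the number of accepted inputs of a circuit can be approximated within a factor $1+\delta$ in deterministic time polynomial in its size and in $1/\delta$, given a $\Sigma_2^p$-oracle. The theorem holds relative to any oracle.

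\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Let $k=2d+1$ and $L=d+1$. Let $\cH_\mu$ be the family with one member for every string of at most $\mu$ bits that describes a switching system with parameters $m$ and $n$. Then $|\cH_\mu|<2^{\mu+1}$.

The rule works in stages $\mu=1,2,4,\dots$. In stage $\mu$, it runs $\Minimax(\cH_\mu,L)$ from the current basis until $V$ is empty. The only change is that the numbers $g(u,\rho)$ are replaced by approximations within a factor $1+\frac1{8k}$. Lemma~\ref{lem:split} does not require the true system to lie in $V$. Together with Lemma~\ref{lem:noforecastSwitching}, it shows that every update multiplies $|V|$ by at most
\[
\Bigl(1+\frac1{8k}\Bigr)^2\Bigl(1-\frac1k\Bigr)\le1-\frac1{2k}.
\]
So stage $\mu$ has $O(k\mu)$ rounds. In the first stage with $\mu\ge\lambda$, the true system is never removed from $V$, so an optimal basis is reached in this stage at the latest. The total number of pivots is $O(Lk\lambda)=O(n^2\lambda)$.

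Definitions~\ref{def:system} and~\ref{def:switching} use a constant number of quantifiers over objects of polynomial size. Hence membership in $\cH_\mu$ is decidable in the polynomial hierarchy. So is membership in $V$, since the history has polynomial length. By Stockmeyer's theorem, the approximations of $g(u,\rho)$ are computable in polynomial time with an oracle from a fixed level of the hierarchy. Words and runs have polynomial length, so testing whether $V$ is empty, maximizing over $\rho$, and minimizing over $u$ add only a constant number of levels. The rule is thus computable in polynomial time with an oracle from the polynomial hierarchy. This oracle lies in $\mathsf{PSPACE}$, and in $\mathsf{P}$ if $\mathsf{P}=\mathsf{NP}$.
\end{proof}

No assumption is needed if only the rewards of a process are unknown.

\begin{observation}\label{obs:ellipsoid}
Given the rational transition probabilities of a Markov decision process in which all policies are admissible, one can run a history-based rule that solves the process for every reward vector $c\in\R^n$. The number of iterations and the time spent by the rule are polynomial in the encoding length of the transition probabilities.
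\end{observation}

\begin{proof}
By~\eqref{eq:schur}, every reduced cost is a linear function $f_{B,i}$ of the rewards, with coefficients of polynomial encoding length. Let $K$ be the polyhedron of all $c'$ with $f_{B,i}(c')\ge1$ whenever $f_{B,i}(c)>0$, and $f_{B,i}(c')\le0$ otherwise. It contains a positive multiple of $c$. We show that, for any rational $c'$, at most $m+1$ pivots either solve the process or reveal an inequality of $K$ that $c'$ violates.

Compute an optimal policy $C$ for the rewards $c'$ by linear programming. As long as some $i\in C$ has $f_{B,i}(c')>0$ at the current policy $B$, apply $\pi_i$. If $i$ does not enter, then $f_{B,i}(c)\le0$, and we have found a violated inequality. Otherwise $|B\cap C|$ grows, which happens at most $m$ times. Once no such $i$ exists, $B$ is optimal for $c'$, by (S2) applied to $B\cup C$. If the process is not yet solved, apply any order. The entering index $i$ has $f_{B,i}(c)>0\ge f_{B,i}(c')$, which again gives a violated inequality.

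With this separation routine, the ellipsoid method~\cite[Thm.~6.4.1]{GLS88} finds a point of $K$ in polynomial time, unless the process is solved earlier. That point violates no inequality of $K$, so one more call solves the process.
\end{proof}

It remains open whether the transition probabilities can be withheld as well. By Theorem~\ref{thm:barrier}, a negative answer to the following question would imply $\mathsf{P}\neq\mathsf{NP}$.

\begin{question}
Is there a history-based rule, computable in polynomial time, with which policy iteration needs polynomially many iterations on all Markov decision processes?
\end{question}

\end{document}
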